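\documentclass[10pt]{amsart}
\usepackage[a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bK}{\mathbf{K}}
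\newcommand{\one}{\mathbf{1}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\ms}{ms}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Stably displaceable Gelfand--Cetlin fibers]{The classification of stably displaceable Gelfand--Cetlin fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stably displaceable fibers of the Gelfand--Cetlin system on every co-adjoint orbit of $\mathrm U(n)$. A fiber becomes displaceable after multiplication by the zero section of some $T^*T^N$ if and only if its pattern is not given by the singular values of the corners of a triangular Toeplitz matrix over a non-Archimedean field. The displacing isotopies are produced from a polynomial identity, using generating functions and the nilpotence theorem. The answer depends on arithmetic: the monotone flag manifold $\Fl(7)$ has a non-displaceable fiber which arises only from fields of residue characteristic two.
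\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which fibers of the Gelfand--Cetlin (GC) system on a flag manifold can be displaced by a Hamiltonian isotopy? Nishinou, Nohara and Ueda \cite{NNU} computed the potential function of the torus fibers and found a non-displaceable one. Cho, Kim and Oh described the topology of all fibers \cite{CKO1}. Deforming the potential by Schubert cycles, they then found segments of non-displaceable fibers in every monotone complete flag manifold \cite{CKO2}. Less is known about displacing fibers, where the main tools have been the group action and McDuff's probes; see \cite{McD,Pa,Xi}. We answer the question for every partial flag manifold and every Kirillov--Kostant--Souriau form, with displacement understood in the stable sense.

Identify $\mathfrak u(n)^*$ with the Hermitian matrices. Let $y_k$ be the upper left $k\times k$ block of $y$, with eigenvalues $u^{(k)}_1\ge\dots\ge u^{(k)}_k$. The array $u=\Phi(y)$ is the \emph{pattern} of $y$. The GC system is the restriction of $\Phi$ to the orbit $\cO_\lambda$ of matrices with spectrum $\lambda$, and its image is the GC polytope $\Delta_\lambda$. We write
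\[
h_{k,i}=u^{(k)}_1+\dots+u^{(k)}_i ,
\]
and regard this as a function of $u$ or of $y$. The pair $(k,i)$ is a \emph{break} of $u$ if $i=k$ or $u^{(k)}_i>u^{(k)}_{i+1}$.

The model for our result is the following classification.

\begin{theorem}[Pabiniak \cite{Pa}, Cho--Kim--Oh \cite{CKO2}]\label{fl3}
For $\lambda=(2,0,-2)$, the fiber over $u$ is non-displaceable if and only if $u^{(1)}=0$ and $u^{(2)}=(x,-x)$ with $0\le x\le1$.
\end{theorem}

We call a compact set $X\subset M$ \emph{stably displaceable} if $X\times T^N$ is displaceable in $M\times T^*T^N$ for some $N\ge0$.

\begin{definition}
Let $K$ be a field of any characteristic with a non-Archimedean absolute value. Given $a_0\in K^\times$ and $a_1,\dots,a_{n-1}\in K$, put $a_j=0$ for $j<0$ and $g_k=(a_{r-s})_{1\le r,s\le k}$. Define an array $u$ by
\[
h_{k,i}(u)=\log\max\{|M| : M\text{ is an }i\times i\text{ minor of }g_k\}.
\]
Thus $u^{(k)}$ lists the logarithms of the non-Archimedean singular values of $g_k$. The arrays obtained in this way are the \emph{Toeplitz patterns}.
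\end{definition}

By Lemma~\ref{pattern}, $i\mapsto h_{k,i}(u)$ is the least concave majorant of $i\mapsto\log|D_{k,i}|$, where
\[
D_{k,i}=\det(a_{k-i+r-s})_{1\le r,s\le i},\qquad D_{k,0}=1 .
\]
So a Toeplitz pattern is read off from $n$ Newton polygons. Our main theorem is the following.

\begin{thmx}\label{thmA}
Let $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ be arbitrary and let $u\in\Delta_\lambda$. The fiber $\Phi^{-1}(u)\subset\cO_\lambda$ is stably displaceable if and only if $u$ is not a Toeplitz pattern.
\end{thmx}

\begin{remark}
The theorem covers non-torus fibers, and it shows in particular that every Toeplitz fiber is non-displaceable in $\cO_\lambda$ itself. Its main content is the displacement of all other fibers. Here we need to allow large $N$, whereas the term `stably displaceable' is often reserved for $N=1$. We give no bound on $N$, and we do not know whether the stabilization can be removed.
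\end{remark}

Consider the monotone case $\lambda=(n-1,n-3,\dots,1-n)$. The center of $\Delta_\lambda$ is given by $h_{i+j,i}=ij$. For a set $S$ of pairs $(i,j)$, define $u_S(t)$ by lowering $h_{i+j,i}$ to $ij-t$ for $(i,j)\in S$. For the sets $S$ below, this segment runs from the center to a point $u_S(1)$ at which $|S|$ disjoint $2\times2$ blocks of the pattern are constant. Segments of this kind are the candidates for non-displaceability proposed in \cite{CKO2}, where $S=\{(1,1)\}$ is one of the cases treated.

\begin{corollary}\label{mono}
\begin{enumerate}
\item For $n\ge5$ and $S=\{(1,1),(1,3)\}$, the fiber over $u_S(t)$ is stably displaceable for all $0<t\le1$.
\item For $n=7$ and $S=\{(1,1),(1,5),(5,1)\}$, the fiber over $u_S(1)$ is not stably displaceable. Every field over which $u_S(1)$ is realized has residue characteristic $2$.
\end{enumerate}
\end{corollary}

The displacements come from a converse to Tamarkin's non-displaceability theorem. Let $G$ be a compact connected Lie group. An object $F$ of the Tamarkin category $\cT_{MU}$ of $G$, with coefficients in complex bordism, has a moment support $\ms(F)\subset\g^*$; see Section~\ref{tam}.

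\begin{thmx}\label{thmB}
For a compact subset $Y$ of a co-adjoint orbit $\cO$ of $G$, the following are equivalent.
\begin{enumerate}
\item[(a)] $Y$ is stably displaceable in $\cO$.
\item[(b)] $Y$ has a compact neighborhood $Z\subset\g^*$ such that every $F\in\cT_{MU}$ with $\ms(F)\subset Z$ is torsion.
\item[(c)] $\mu^{-1}(Y)$ is stably displaceable in every Hamiltonian $G$-manifold with proper moment map $\mu$.
\end{enumerate}
\end{thmx}

To deduce Theorem~\ref{thmA}, we let $H_*(\Omega\mathrm U(n))$ act on sheaves. This is the coordinate ring of the group of triangular Toeplitz matrices, and Schubert cycles correspond to minors. If $u$ is not a Toeplitz pattern, the minors satisfy an identity which makes every sheaf near the fiber torsion. That condition (b) involves only untwisted $MU$-modules is what makes this computation sufficient. The geometric construction needs much more, namely a stable null-homotopy with coefficients twisted over $\Omega G$. Section~\ref{solv} closes this gap.

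\begin{remark}
Several ingredients have a history. Toeplitz matrices appear in Peterson's description of quantum cohomology, and Rietsch \cite{Ri1} identified them with the critical points of the superpotential. Valuations of totally positive critical points are studied in \cite{JR,Ri2}. The action of $H_*(\Omega G)$ on quantum cohomology is due to Savelyev \cite{Sa}, extending Seidel's construction, and Chow \cite{Ch} computed it for flag manifolds. Tamarkin \cite{Ta} used sheaves on a compact group to prove non-displaceability in $\C P^n$. Entov and Polterovich \cite{EP} observed that a contractible Hamiltonian loop can yield a stable displacement. Our generating functions are broken geodesics in the style of \cite{LS}. The vanishing line argument of Section~\ref{solv} follows the strategy of \cite{DHS,HS}, and Lemma~\ref{steep} adapts a construction of J.~Smith \cite[Appendix C]{Ra}.
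\end{remark}

\section{Sheaf theory on Gelfand--Cetlin systems}\label{sheaves}

In this section we recall the Tamarkin category and attach kernels to Schubert cycles. We then decide which GC fibers carry non-torsion sheaves.

\subsection{The Tamarkin category of a compact group}\label{tam}

Give $G$ a bi-invariant metric. Let $\Omega$ be the group of $C^1$ paths in $G$ that start and end at $1$. Write a covector at $g$ as $(g,y)$, where $y\in\g^*$ acts by $v\mapsto\langle y,g^{-1}v\rangle$. Put
\[
J_R(g,y)=y,\qquad J_L(g,y)=\Ad_g^*y,\qquad (g,\Ad^*_{g'}y)\cdot(g',y)=(gg',y).
\]
Stable displaceability does not depend on the signs of the symplectic forms on $M$ and $T^*T^N$, so we choose these signs as convenient.

Let $E$ be $\Z$ or $MU$. Sheaves of $E$-modules on the group $G\times\R$ have a convolution $*$, defined with compact supports. Put $\one=E_{\{1\}\times[0,\infty)}$. The Tamarkin category $\cT_E$ consists of the sheaves $F$ with $F*\one\cong F$. Translation by $c$ in $t\in\R$ is denoted by $T_c$. For $c\ge0$ there is a natural morphism $\tau_c\colon F\to T_cF$, and $F$ is \emph{torsion} if some $\tau_c$ vanishes.

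Let $\Lambda(F)\subset T^*G$ be the closure of the set of $\nu$ such that $(-\nu,dt)\in SS(F)$ at some $t$. The \emph{moment support} is $\ms(F)=J_L(\Lambda(F))$. A morphism is an \emph{isomorphism over} an open set $U\subset\g^*$ if the moment support of its cone misses $U$. We use three known facts.

\begin{itemize}
\item[(S1)] We have $\Lambda(F*F')\subset\Lambda(F)\cdot\Lambda(F')$, and $\Lambda(F)=\emptyset$ only if $F=0$. The objects with $\Lambda$ in a given closed set are closed under cones and colimits.
\item[(S2)] On any closed manifold, if $\Lambda(F)$ is compact and displaceable, then $F$ is torsion.
\item[(S3)] For closed $Z\subset\g^*$ there is a triangle $\mathcal Q\to\one\to\mathcal P$ with $\ms(\mathcal P)\subset Z$ and $\ms(\mathcal Q)\cap\Int Z=\emptyset$.
\end{itemize}

The estimate in (S1) follows from the bounds for proper direct images \cite[\S5.4]{KS} and for direct images along linear maps \cite[Theorem 1.16]{GS}. Fact (S2) is Tamarkin's theorem \cite{Ta}, \cite[Theorem 6.2]{GS}. Fact (S3) is \cite[Theorem 1.1]{Zh}; see also \cite[\S6]{KSZ}. The proofs in \cite{KS,GS} apply unchanged to unbounded complexes and to modules over a ring spectrum, because the non-characteristic deformation lemma holds there \cite{RS}; see \cite[\S\S3, 5]{Zh}.

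\begin{lemma}\label{perturb}
Let $\alpha,\beta\colon F\to F'$. If $\alpha$ is an isomorphism over $U$ and $\beta$ factors through $\tau_\delta$ with $\delta>0$, then $\alpha+\beta$ is an isomorphism over $U$.
\end{lemma}

\begin{proof}
Let $C$ be the cone of $\alpha+\beta$. Convolution with $E_{[0,\delta)}$ kills $\tau_\delta$, so $\ms(C*E_{[0,\delta)})$ misses $U$. Now $C=\colim_m C*E_{[0,m\delta)}$, and each term is an iterated extension of translates of $C*E_{[0,\delta)}$.
\end{proof}

For continuous maps $\pi\colon P\to G$ and $f\colon P\to\R$, put
\[
[P,\pi,f]=(\pi\times\mathrm{id})_!\,E_{\{t\ge f\}} .
\]
The convolution of two such kernels is $[P\times P',\pi\pi',f+f']$. Restricting to a closed subset of $P$, or increasing $f$, gives a morphism out of $[P,\pi,f]$.

Let $\psi$ be a smooth function near $g\in G$. The \emph{microlocal stalk} of $F$ at $\psi$ is $(\Gamma_{\{t\ge\psi\}}F)_{(g,\psi(g))}$. By the definition of the microsupport, $\ms(F)$ misses an open set $U$ exactly when these stalks vanish for all $\psi$ with $J_L(d\psi(g))\in U$. For a compact polyhedron $P$, proper base change shows that the microlocal stalk of $[P,\pi,f]$ is
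\begin{equation}\label{stalk}
\Gamma\big(P_\psi;\Gamma_{\{\varphi\ge0\}}E_P\big),\qquad \varphi=f-\psi\circ\pi,\quad P_\psi=\pi^{-1}(g)\cap\varphi^{-1}(0).
\end{equation}

Let $\cT^\infty_E$ have the objects of $\cT_E$ and the morphisms $\colim_c\Hom(F,T_cF')$. A morphism has \emph{level} $c$ if it comes from $\Hom(F,T_cF')$. Levels add under composition. In $\cT_E^\infty$, a kernel with compact $P$ does not depend on $f$.

Let $Q\to\Omega$ be a map from a finite polyhedron. On the cone $CQ=Q\times[0,1]/Q\times0$, put $\pi(q,s)=q(s)$ and $f=-c(1-s)$. Restriction to the apex, and evaluation on a class $\sigma\in E_d(Q)$ of the base, give morphisms
\[
\iota\colon[CQ,\pi,f]\to T_{-c}\one,\qquad \sigma\colon[CQ,\pi,f]\to\one[-d].
\]

\begin{lemma}\label{action}
Suppose that $\ms(X)$ is compact. Then $\iota*X$ is invertible in $\cT_E^\infty$, and $[\sigma]=(\sigma*X)\circ(\iota*X)^{-1}$ defines a ring homomorphism from $E_*(\Omega)$ to the graded endomorphism ring of $X$ in $\cT_E^\infty$.
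\end{lemma}

\begin{proof}
Let $L$ bound the speeds of the loops. If $L|d\psi(g)|<c$, then $\varphi$ increases strictly along the rays of $CQ$ near $P_\psi$. Hence the sheaf in \eqref{stalk} vanishes away from the apex, where it is $E$. So $\iota$ is an isomorphism over a ball whose radius grows with $c$, and $\iota*X$ is invertible for large $c$ by (S1).

The construction is natural in $Q$, so it gives an additive map on $E_*(\Omega)$. Let $\cK$ be the kernel of $CQ$, and omit $*X$ from the notation. The map $C(Q\times Q')\to CQ\times CQ'$ shows that $[\sigma\sigma']=\sigma\circ(\cK*[\sigma'])\circ\iota^{-1}$. By the interchange law, $(\cK*[\sigma'])\circ\iota^{-1}=\iota^{-1}\circ[\sigma']$.
\end{proof}

Without the variable $t$, the same formula makes $H_*(\Omega)$ act naturally on every local system on $G$. Up to inversion of loops, this action is the monodromy.

\subsection{Schubert cycles and Toeplitz minors}

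For the rest of this section, $G=\mathrm U(n)$. We identify $\g$ with the Hermitian matrices so that $\exp A=e^{2\pi\sqrt{-1}A}$, and we use the trace pairing. Let $\Gr(i,k)$ be the space of orthogonal projections of rank $i$ in $\C^k\subset\C^n$. It maps to $\Omega$ by $\eta\mapsto(s\mapsto\exp s\eta)$.

Let $x$ be the complex orientation of $E$. Let $a_j\in E_{2j}(\Omega)$ be the image of the class dual to $x^j$ on $\Gr(1,n)=\C P^{n-1}$. This gives a ring homomorphism
\[
R:=\Z[a_0^{\pm1},a_1,\dots,a_{n-1}]\longrightarrow E_*(\Omega),
\]
which is an isomorphism for $E=\Z$ \cite{Bo}.

The Schur polynomials $s_\nu$ in the Chern roots, for $\nu$ in the $i\times(k-i)$ box, form a basis of $E^*(\Gr(i,k))$. We call the elements $\sigma_\nu$ of the dual basis the \emph{Schubert classes}. The class of the full box is a fundamental class, since the corresponding $s_\nu$ is the class of a point.

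\begin{lemma}
The image of $\sigma_\nu$ in $E_*(\Omega)$ is $\det(a_{\nu_r-r+s})_{1\le r,s\le i}$. In particular, the fundamental class maps to $D_{k,i}$.
\end{lemma}

\begin{proof}
View the map $\Gr(i,k)\to\Omega$ as a class in $(E\wedge\Omega_+)^0(\Gr(i,k))$. On the flag bundle, each loop is a product of $i$ loops of lines. So this class pulls back to $\prod_{r=1}^i\sum_ja_jx_r^j$. By Cauchy's identity this equals $\sum_\nu\det(a_{\nu_r-r+s})\,s_\nu$. The $s_\nu$ outside the box vanish, and the pullback is injective.
\end{proof}

These determinants are the minors in the first $i$ columns of $g_k$. Every other $i\times i$ minor is a skew Schur function, and hence an integral combination of them.

\begin{lemma}\label{pattern}
A homomorphism $\chi\colon R\to K$ has pattern $u$ if and only if
\begin{enumerate}
\item $\log|\chi(\sigma)|\le h_{k,i}(u)$ for all $(k,i)$ and all Schubert classes $\sigma$ of $\Gr(i,k)$, and
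\item $\log|\chi(D_{k,i})|=h_{k,i}(u)$ at every break of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (1) and (2), and let $u'$ be the pattern of $\chi$. The concave function $i\mapsto h_{k,i}(u')$ is at most $h_{k,i}(u)$, with equality at $0$ and at the breaks of $u$. Between these points $h_{k,i}(u)$ is linear in $i$, so $u'=u$.

Conversely, let $\chi$ have pattern $u$. Then (1) is clear, as is (2) for $i=k$. Let $(k,i)$ be a break with $i<k$. Divide $\bigwedge^ig_k$ by its largest entry and reduce to the residue field. By the Smith normal form, the result is $v\otimes w^*$ for decomposable vectors $v$ and $w^*$. It commutes with $\bigwedge^i(1+S)$, where $S$ is the shift matrix. So $v$ and $w^*$ correspond to $i$-dimensional subspaces invariant under $S$ and $S^t$ respectively. There is exactly one such subspace in each case. Hence the only non-zero entry is the lower left one, which comes from $D_{k,i}$.
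\end{proof}

Let $R_u$ be obtained from $R$ by inverting the $D_{k,i}$ at the breaks of $u$. Give the Schubert classes of $\Gr(i,k)$ the weight $h_{k,i}(u)$, and give these inverses the weight $-h_{k,i}(u)$.

\begin{lemma}\label{null}
If $u\in\Delta_\lambda$ is not a Toeplitz pattern, then $1\in R_u$ is an integral combination of monomials of negative weight in these elements.
\end{lemma}

\begin{proof}
The elements generate $R_u$. Let $\|x\|$ be the infimum of the numbers $e^w$ such that $x$ is an integral combination of monomials of weight at most $w$. This is a submultiplicative seminorm. If the conclusion fails, then $\|1\|=1$, and the completion is a non-zero Banach ring. It has a bounded multiplicative seminorm \cite[Theorem 1.2.1]{Be}, which is non-Archimedean because it is at most $1$ on $\Z$. The map to its residue field satisfies the conditions of Lemma~\ref{pattern}.
\end{proof}

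\begin{example}
Let $\lambda=(2,0,-2)$. Lemma~\ref{pattern} gives $|a_0|=1$ and $|a_2|=|a_1^2-a_0a_2|=e^2$. These conditions can be met exactly when $|a_1|\le e$. Then $u^{(1)}=0$ and $u^{(2)}=(x,-x)$ with $x=\max(0,\log|a_1|)$. This is the segment of Theorem~\ref{fl3}.
\end{example}

\subsection{Kernels of Schubert cycles}

Fix $(k,i)$, and abbreviate $\Gr=\Gr(i,k)$, $h=h_{k,i}$ and $D=D_{k,i}$. Note that $h(y)=\max_{\eta\in\Gr}\tr(y\eta)$. Let $P'$ be the convex hull of $0$ and $\frac12\Gr$. For $c\in\R$, put
\[
\cK_c=[\,P'\times P',\ \exp A_1\exp A_2,\ -cw\,],\qquad w=1-\frac{\tr A_1+\tr A_2}{i}\in[0,1].
\]
The map $(\eta,s)\mapsto(s\eta/2,s\eta/2)$ embeds $C\Gr$ in $P'\times P'$, compatibly with $\pi$ and $f$. So we obtain $\iota\colon\cK_c\to T_{-c}\one$, and $\sigma\colon\cK_c\to\one[-\deg\sigma]$ for each Schubert class.

For $\delta>0$, increasing $f$ gives morphisms
\begin{equation}\label{compare}
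\cK_{c+\delta}\to\cK_c,\qquad T_{-\delta}\cK_{c-\delta}\to\cK_c .
\end{equation}
The first commutes with $D$ and turns $\iota$ into $\tau_\delta\iota$. The second commutes with $\iota$ and turns $D$ into $\tau_\delta D$.

\begin{proposition}\label{local}
\begin{enumerate}
\item $\Phi\circ J_L=\Phi\circ J_R$ on $\Lambda(\cK_c)$.
\item $\iota$ is an isomorphism over $U^-_c=\{h<c\}$.
\item $D$ is an isomorphism over $U^+_c=\{y: h(y)>c,\ (k,i)\text{ is a break of }\Phi(y)\}$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{calc}.

\subsection{Torsion and non-torsion sheaves on the fibers}

\begin{proposition}\label{torsion}
If $u\in\Delta_\lambda$ is not a Toeplitz pattern, then $Y=\Phi^{-1}(u)$ satisfies condition \textup{(b)} of Theorem~\ref{thmB}.
\end{proposition}

\begin{proof}
Let $\epsilon>0$. Choose a compact neighborhood $Z$ of $Y$ on which $|h_{k,i}-h_{k,i}(u)|<\epsilon$ for all $(k,i)$, and on which the breaks of $u$ remain breaks. Suppose that $\ms(X)\subset Z$.

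Apply Proposition~\ref{local} and (S1) with $c=h_{k,i}(u)+\epsilon$. Then $\iota*X$ is invertible in $\cT_{MU}$, so each Schubert class of $\Gr(i,k)$ acts on $X$ with level $h_{k,i}(u)+\epsilon$. At a break, take instead $c=h_{k,i}(u)-\epsilon$. Then $D*X$ is invertible, so $[D_{k,i}]$ has an inverse of level $-h_{k,i}(u)+\epsilon$.

Thus $R_u$ acts on $X$. Take the part of degree $0$ of the identity in Lemma~\ref{null}. For small $\epsilon$ it shows that $\mathrm{id}_X$ has a negative level $-\delta$. This means that
\[
\tau_c\circ(\mathrm{id}-\tau_\delta x)=0
\]
for some $c\ge0$ and some $x\colon X\to T_{-\delta}X$. By Lemma~\ref{perturb}, $\mathrm{id}-\tau_\delta x$ is invertible. Hence $\tau_c=0$.
\end{proof}

\begin{proposition}\label{nontorsion}
If $u$ is a Toeplitz pattern, then there is a non-torsion $F\in\cT_\Z$ with $\ms(F)\subset\Phi^{-1}(u)$.
\end{proposition}

\begin{proof}
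Let $\chi\colon R\to K$ have pattern $u$, with $K$ complete. Filter $K[\beta^{\pm1}]$ by the absolute value, where $\deg\beta=2$. There is a colimit-preserving symmetric monoidal functor from filtered complexes to the Tamarkin category of a point, which sends a generator in filtration $e^s$ to $\Z_{[-s,\infty)}$. It turns our filtered ring into a commutative algebra $\mathfrak K$, whose stalk at $t$ is $(K/\{|x|<e^{-t}\})[\beta^{\pm1}]$. On a $\mathfrak K$-module $F$, a scalar with $|x|\le e^c$ acts as a morphism $T_{-c}F\to F$, which is invertible if $|x|=e^c$. We use $\beta$ to suppress even shifts.

Enumerate the pairs $(k,i)$, and let $F_0=\one*\mathfrak K$. If $(k,i)$ is the $j$-th pair, put $c=h_{k,i}(u)$ and let $F_j$ be the cone of
\[
\theta=D-\chi(D)\,\iota\colon\ \cK_c*F_{j-1}\longrightarrow F_{j-1}.
\]
Let $F$ be the last of these $\mathfrak K$-modules.

\smallskip\noindent\textbf{Step 1. The support.}
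By Proposition~\ref{local}(1) and (S1), $\Phi(\ms F_j)\subset\Phi(\ms F_{j-1})$. The first morphism in \eqref{compare} is an isomorphism over $U^+_{c+\delta}$, because $D$ is one on both its source and its target. It turns $\theta$ into $D-\chi(D)\tau_\delta\iota$. By Lemma~\ref{perturb}, $\theta$ is an isomorphism over $U^+_{c+\delta}$ for every $\delta>0$, and hence over $U^+_c$. If $(k,i)$ is a break of $u$, then $|\chi(D)|=e^c$. The second morphism in \eqref{compare} then shows in the same way that $\theta$ is an isomorphism over $U^-_c$.

So every $y\in\ms(F)$ satisfies $h_{k,i}(y)\le h_{k,i}(u)$ at the breaks of $\Phi(y)$, and $h_{k,i}(y)\ge h_{k,i}(u)$ at the breaks of $u$. By concavity in $i$, both inequalities hold for all $i$. Thus $\Phi(y)=u$.

\smallskip\noindent\textbf{Step 2. Non-triviality.}
For $X\in\cT_\Z$, put $X_\infty=\lim_m X|_{G\times\{m\}}$, with the limit taken along $\tau_1$. This functor is exact, inverts the $\tau_c$, and kills torsion objects. For a compact polyhedron $P$ we have $([P,\pi,f]*X)_\infty=\pi_*\Z_P*X_\infty$. Indeed, we may replace $f$ by $0$, and convolution with $\pi_*\Z_P$ commutes with limits. Since $K$ is complete, $(F_0)_\infty$ is the skyscraper $K[\beta^{\pm1}]$ at $1$.

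Let $\mathcal L$ be the universal local system on $G$, whose stalk is $C_*(\Omega)$. Then $\mathcal N_j=(F_j)_\infty*\mathcal L$ is a local system, and it is the cone of $[D]-\chi(D)$ on $\mathcal N_{j-1}$. Let $M_j$ be the homology of its stalk. This is a module over the Noetherian ring $R\otimes K[\beta^{\pm1}]$, and $M_0$ is free of rank one. The long exact sequence of the cone is linear over this ring. So $M_j$ is finitely generated and contains $M_{j-1}/(D-\chi(D))M_{j-1}$.

All the elements $D-\chi(D)$ lie in the prime ideal defined by $\chi$. By Nakayama's lemma, the localization of each $M_j$ at this ideal is non-zero. Hence $F_\infty\neq0$.
\end{proof}

\section{Displacement by generating functions}\label{gen}

\subsection{Outline of Sections~\ref{gen} and~\ref{solv}}

From now until Section~\ref{proofs}, $G$ is any compact connected Lie group, $Y\subset\g^*$ is compact, and $\rho=\max_Y|y|$. Our aim is the implication (b)$\Rightarrow$(c).

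To a generating function we attach a space $\cX\simeq\Omega$, a function $v$ on $\cX$, and a sphere in $\{v>0\}$. The \emph{disc problem} asks for a null-homotopy of this sphere in $\{v>0\}$. Proposition~\ref{displace} turns a solution into a displacement. Proposition~\ref{bordism} derives from (b) a solution in complex bordism only. In Section~\ref{solv} we improve this to a true solution by taking products of generating functions.

\subsection{Admissible generating functions}

A \emph{generating function} $A=(V,\pi,f)$ consists of a Euclidean space $V$ and smooth maps $\pi\colon V\to G$ and $f\colon V\to\R$. We require that $\pi$ and $f-Q$ have bounded first derivatives for some non-degenerate quadratic form $Q$. Paths $(\pi_s,f_s)$ are piecewise smooth, with fixed $Q$ and uniform bounds.

A point $a$ is \emph{critical over} $y$ if $df=\langle y,\pi^{-1}d\pi\rangle$ at $a$. The \emph{speed} of a path at such a point is
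\[
\partial_sf_s(a)-\langle y,\pi_s^{-1}\partial_s\pi_s(a)\rangle .
\]
We only consider speeds at points that are critical over some $y\in Y$.

\begin{definition}\label{admissible}
$A$ is \emph{admissible} if there are a maximal $Q$-positive subspace $V_+$, on which $f\ge0$, and a path from $(1,Q)$ to $(\pi,f)$ with the following properties. Each $\pi_s$ equals $1$ on $V_+$. Every critical point of $(\pi_s,f_s)$ over $Y$ lies in $V_+$ and satisfies $\partial_sf_s=0$.
\end{definition}

Such a path has speed zero. The product $(V\oplus V',\pi\pi',f+f')$ of admissible functions is admissible. Indeed, if $(a,a')$ is critical over $y\in Y$, then so is $a'$. Hence $\pi'_s(a')=1$, and $a$ is critical over $y$ too.

Let $\cX(A)$ be the space of pairs $(a,\gamma)$, where $a\in V$ and $\gamma$ is a $C^1$ path from $1$ to $\pi(a)$. Put
\[
v(a,\gamma)=f(a)-\rho\max|\gamma'| .
\]
Using constant paths, we regard $V_+$ as a subspace of $\cX(A)$. The formula $s\mapsto\gamma(s)\pi(sa)^{-1}$ defines a homotopy equivalence $\cX(A)\to\Omega$, which sends $V_+$ to the constant loop. The function $v$ is superadditive under the product $\cX(A)\times\cX(A')\to\cX(AA')$. This product covers the product of $\Omega$ up to homotopy, as one sees on the fibers over $0$.

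\subsection{From a disc to a displacement}

\begin{proposition}\label{displace}
Let $A$ be admissible, and suppose that a large sphere in $V_+$ is null-homotopic in $\{v>0\}\subset\cX(A)$. Then $X=\mu^{-1}(Y)$ is stably displaceable in every Hamiltonian $G$-manifold $M$ with proper moment map.
\end{proposition}

\begin{proof}
\textbf{Step 1. Straightening the disc.}
Put $|z|^2=Q(z)$ on $V_+$. After smoothing, the hypothesis gives a map $z\mapsto(d(z),\gamma_z)$ from $V_+$ to $\{v>0\}$ that is the inclusion outside a compact set. Let $\ell(z)=\max|\gamma_z'|$. Choose $\delta\in(0,1)$ and $\epsilon>0$ such that
\[
f(d(z))-\delta|z|^2-\rho\,\ell(z)\ge3\epsilon\qquad\text{for all }z .
\]
On $V'=V\oplus V_+$, let $Q'(a,z)=Q(a)-\delta|z|^2$. The diagonal $\Delta=\{(z,z):z\in V_+\}$ is a maximal positive subspace. Cutting off the vector field $(d(z)-z,0)$ gives a compactly supported isotopy $\Theta_s$ of $V'$ with $\Theta_1(z,z)=(d(z),z)$.

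Follow the path of Definition~\ref{admissible}, with $-\delta|z|^2$ added, and then compose with $\Theta_s$. This is a path of speed zero from $(1,Q')$ to
\[
(\pi',f')=\big(\pi(a),\,f(a)-\delta|z|^2\big)\circ\Theta_1 .
\]
Write $x=(x_+,x_-)$ with $x_+\in\Delta$, and choose norms with $Q'=|x_+|^2-|x_-|^2$. We regard $\gamma$ and $\ell$ as functions of $x_+$.

\smallskip\noindent\textbf{Step 2. Descending.}
Let $L$ bound the derivatives of $\pi'$ and $f'-Q'$, and put $b=(1+\rho)L$. The function $f'(x_+,0)-\rho\,\ell(x_+)-2\epsilon$ is at least $\epsilon$, and it is at least $|x_+|^2-L|x_+|-\mathrm{const}$. So for large $R$ it dominates
\[
\alpha(x_+)=\big(\sqrt{R^2+|x_+|^2}-R\big)^2 .
\]
Put
\[
f''(x)=\epsilon+\alpha(x_+)-|x_-|^2-\big(\sqrt{\epsilon^2+b^2|x_-|^2}-\epsilon\big).
\]
Then $f''-Q'$ has bounded derivative, and $f'-f''\ge\rho\,(\ell(x_+)+L|x_-|)$. Consider the path
\[
\pi_s(x)=\gamma_{x_+}(1-s)\,\pi'(x_+,0)^{-1}\,\pi'(x_+,(1-s)x_-),\qquad f_s=(1-s)f'+sf''
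\]
from $(\pi',f')$ to $(1,f'')$. Since $|\partial_s\pi_s|\le\ell(x_+)+L|x_-|$, its speed is non-positive.

Finally, interpolate linearly from $f''$ to $Q'+\epsilon$. Each intermediate function has a single critical point, at $0$, with value $\epsilon$. So this last piece has speed zero.

\smallskip\noindent\textbf{Step 3. Closing the loop.}
Parametrize the whole path from $(1,Q')$ to $(1,Q'+\epsilon)$ by $s\in[0,1]$, so that it is stationary near its corners and ends. Subtract $\epsilon s$. The result is a loop of negative speed. In other words, we have smooth maps $\Pi\colon V'\times S^1\to G$ and $F\colon V'\times S^1\to\R$ such that
\begin{equation}\label{nocrit}
dF\neq\langle y,\Pi^{-1}d\Pi\rangle\quad\text{at every point, for every }y\in Y .
\end{equation}
If $x_0\in\Delta$ is far from the origin, then $\Pi(x_0,s)=1$ for all $s$.

Let $\vartheta(x)$ be a cut-off function that equals $1$ for $|x|\le R'$, vanishes for $|x|\ge2R'$, and satisfies $|d\vartheta|\le2/R'$. For $0\le r\le1$, put
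\[
\Pi_r(x,s)=\Pi\big(x_0+r\vartheta(x)(x-x_0),s\big),\qquad F_r=Q'+r\vartheta\,(F-Q').
\]
The $x$-derivatives of $\Pi_1$ and $F_1-Q'$ are bounded independently of $R'$, whereas $|dQ'|=2|x|$. So $(\Pi_1,F_1)$ satisfies \eqref{nocrit} when $R'$ is large.

\smallskip\noindent\textbf{Step 4. The isotopy.}
On $M\times T^*(V'\times S^1)$, the Hamiltonian $\langle\mu,\partial_r\Pi_r\,\Pi_r^{-1}\rangle-\partial_rF_r$ generates the isotopy
\[
(m,q,p)\longmapsto\big(\Pi_r(q)m,\ q,\ p+d(F_r-Q')-\langle\mu(m),\Pi_r^{-1}d\Pi_r\rangle\big).
\]
Let $L_0$ be the graph of $dQ'$ and let $L_1$ be the zero section of $T^*V'$. By \eqref{nocrit}, the isotopy moves $X\times L_0\times S^1$ off $M\times L_1\times S^1$. Only a compact part of the first set moves, so we may cut off the Hamiltonian to have compact support.

Let $N=\dim V'$. On a circle of length $l$, take a function with exactly two critical points that is quadratic on an interval of length $l/4$ about each of them. Let $w$ be the sum of $N$ copies of it on $T^N$. The graph of $dw$ meets the zero section in $2^N$ points. About these points there are disjoint Darboux charts, of size tending to infinity with $l$, in which the two Lagrangians are transverse planes. Any such pair of planes is linearly symplectomorphic to $(L_0,L_1)$.

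For large $l$, insert the isotopy above into each chart. It moves $X\times\mathrm{graph}(dw)\times S^1$ off $M\times T^N\times S^1$. Since the graph is Hamiltonian isotopic to the zero section, $X\times T^{N+1}$ is displaceable.
\end{proof}

\subsection{From torsion to a null-bordism}

\begin{proposition}\label{bordism}
Suppose that $Y$ satisfies \textup{(b)}. Then there are an admissible $A$ and a ball $D\subset V_+$, with $f>1$ outside its interior, such that $[D,\partial D]=0$ in $MU_*(\cX(A),\{v>1\})$.
\end{proposition}

\begin{proof}
Let $Z$ be as in (b), and take $\mathcal Q\to\one\to\mathcal P$ from (S3). Since $\mathcal P$ is torsion, some $\tau_c\colon\one\to T_c\one$ factors through $T_c\mathcal Q$. Choose a smooth $H\colon\g^*\to[0,1]$ that vanishes near $Y$ and equals $1$ outside a compact subset of $\Int Z$. Then $H=1$ on $\ms(\mathcal Q)$.

Fix $s>2(c+2)$. On $V=(\g\times\g^*)^m$ and for $0\le r\le s$, put
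\[
\pi(\xi,p)=\exp\xi_1\cdots\exp\xi_m,\qquad f_r=\sum_{j=1}^m\Big(\langle p_j,\xi_j\rangle+\frac rmH(p_j)\Big).
\]
The point $(\xi,p)$ is critical over $y$ exactly when
\begin{equation}\label{crit}
\xi_j=-\frac rm\,dH(p_j),\qquad p_j=(d\exp_{\xi_j})^*y_j,\qquad y_m=y,\qquad y_{j-1}=\Ad^*_{\exp\xi_j}y_j .
\end{equation}
If $y$ is outside a large ball, then $\xi=0$. Otherwise $p_j=y_j+O(m^{-1})$. Since $H$ Poisson commutes with itself, $H(y_{j-1})-H(y_j)=O(m^{-2})$. Fix $m$ so large that
\begin{itemize}
\item[(i)] $|H(p_j)-H(y)|<1/4$ at every critical point, and
\item[(ii)] $\xi=0$ and $p_j=y$ whenever $y\in Y$.
\end{itemize}

\noindent\textbf{Step 1. The continuation map.}
Put $\mathcal G_r=[V,\pi,f_r]$. A closed half-space has no compactly supported cohomology, so $\mathcal G_0$ is a shift of $\one$. Let $\mathcal C=[\,[0,s]\times V,\pi,f_r-r/2\,]$. The shifted continuation map factors as
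\[
T_{-s/2}\mathcal G_0\longrightarrow\mathcal C\longrightarrow T_{-s/2}\mathcal G_s .
\]
The composite of the first arrow with the restriction $\mathcal C\to\mathcal G_0$ is $\tau_{s/2}$.

The fiber of this restriction is the direct image of the constant sheaf on $\{0<r\le s,\ t\ge f_r-r/2\}$. Both ends of the interval contribute only negative multiples of $dr$ to the microsupport. Approximate solutions of \eqref{crit} with bounded $y$ are bounded. So by \cite[Theorem 1.16]{GS}, each covector in $\Lambda$ of this fiber comes from a solution of \eqref{crit} with $\partial_rf_r\le1/2$. By (i), such a covector has $H\circ J_R\le3/4$. By (S1), $\mathcal C*\mathcal Q\to\mathcal G_0*\mathcal Q$ is therefore invertible.

It follows that $\mathcal G_0*\mathcal Q\to\mathcal G_s*\mathcal Q$ factors through $\tau_{s/2}$. By the choice of $c$ and the naturality of $\tau$, the composite $\mathcal G_0\to T_c\mathcal G_0\to T_c\mathcal G_s$ factors through $\tau_{s/2}\colon\mathcal G_0\to T_{s/2}\mathcal G_0$.

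Let $B$ be an open geodesic ball about $1$ whose radius is less than the injectivity radius and whose radius times $\rho$ is less than $1$. Apply $\Gamma_c(B\times\{c+2\};-)$. This inverts $\mathcal G_0\to T_c\mathcal G_0$ and kills $T_{s/2}\mathcal G_0$. So $\mathcal G_0\to\mathcal G_s$ induces zero on $\Gamma_c(B\times\{2\};-)$. By Poincar\'e duality on the open set $U=\pi^{-1}(B)\subset V$, the map
\begin{equation}\label{zero}
MU_*(U,U\cap\{f_0>2\})\longrightarrow MU_*(U,U\cap\{f_s>2\})
\end{equation}
is zero.

\smallskip\noindent\textbf{Step 2. The generating function.}
Let $\kappa(p)$ be a smooth non-decreasing function of $|p|$ that vanishes for $|p|\le\sqrt m\,\rho$ and equals $|p|^2$ for large $|p|$. Put
\[
A=(V,\pi,f_s+\kappa),\qquad Q=\langle p,\xi\rangle+|p|^2,\qquad V_+=\{\xi=0\}.
\]
Critical points over $Y$ have $|p_j|\le\rho$, so $\kappa$ does not affect them. To see that $A$ is admissible, first decrease $r$ from $s$ to $0$ and use (ii). Next replace $\pi(\xi)$ by $\pi(r\xi)$, with $r$ decreasing from $1$ to $0$. Finally, interpolate linearly from $\kappa$ to $|p|^2$. At every stage the critical points over $Y$ have $\xi=0$, and the derivative of the function along the path vanishes there.

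Short geodesics give a map $U\to\cX(A)$ that sends $U\cap\{f_s+\kappa>2\}$ into $\{v>1\}$. For small $\epsilon$ and large $R$, the disc $\{(\xi,R\xi):|\xi|\le\epsilon\}$ defines a class in the source of \eqref{zero}. The homotopy $((1-r)\xi,R\xi)$ deforms it to a ball $D\subset V_+$. Along the boundary, $f_s+\kappa\ge\kappa(R\xi)>2$. Hence $[D,\partial D]=0$.
\end{proof}

\section{Solvability of the disc problem}\label{solv}

\subsection{Weighted complexes}

Let $\cD=\mathrm{Fun}(\Omega,\mathrm{Sp})$ be the category of spectra parametrized by $\Omega$, with the convolution product $\otimes$ and unit $\mathbb S$. It is braided, because $\Omega$ is a double loop space. Its compact objects are dualizable. A pair of spaces $(K,K')$ over $\Omega$ has a fiberwise suspension spectrum $\Sigma_\Omega(K,K')\in\cD$.

The colimit $F\mapsto|F|$ is a monoidal functor to spectra, and $|\Sigma_\Omega(K,K')|=\Sigma^\infty K/K'$. Its right adjoint sends $E$ to the constant family $E_\Omega$. There is a natural equivalence
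\begin{equation}\label{proj}
F\otimes E_\Omega\simeq(|F|\wedge E)_\Omega .
\end{equation}

\begin{definition}
A \emph{weighted complex} $\bK$ is a finite CW complex $K$ over $\Omega$, together with a function $\wt$ from its cells to $\R\cup\{\infty\}$ and a distinguished cell $D$ of weight $0$. We require that each $K_a=\{\wt\ge a\}$ be a subcomplex, and that $\overline D$ be a disc over the constant loop with boundary in $K_\infty$.
\end{definition}

The product of weighted complexes is formed by adding weights and multiplying loops. Let $k=\dim D$. For $a\le b$, put $\cW(a,b)=\Sigma^{-k}\Sigma_\Omega(K_a,K_b)$. If $a\le0<b$, then $D$ defines a morphism $e\colon\mathbb S\to\cW(a,b)$. There are products
\begin{equation}\label{prod}
\cW_{\bK}(a,b)\otimes\cW_{\bK'}(a',b')\longrightarrow\cW_{\bK\times\bK'}\big(a+a',\min(a+b',a'+b)\big),
\end{equation}
which send $e\otimes e$ to $e$.

We say that $\bK$ \emph{kills} $F\in\cD$, with \emph{loss} $c\ge0$ and \emph{gain} $\delta>0$, if the morphism
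\[
e\otimes F\colon F\to\cW(-c,\delta)\otimes F
\]
is null. In that case any product $\bK\times\bK'$ does the same.

\begin{lemma}\label{kill}
Let $F$ be an $s$-fold extension of objects that $\bK$ kills with loss $c$ and gain $\delta$. Then for every $t>0$, some power of $\bK$ kills $F$ with loss $sc$ and gain $t$. In particular, the objects killed by some power of $\bK$ form a thick subcategory.
\end{lemma}

\begin{proof}
Suppose first that $s=1$. Then $e\otimes F$ is homotopic, in $\cW(-c,\infty)\otimes F$, to a morphism $x\colon F\to\cW(\delta,\infty)\otimes F$. In the $j$-fold iterate of $e\otimes F$, replace the factors by $x$ one at a time. At each step one factor has weight at least $-c$ and the others have weight at least $0$. The final morphism has weight at least $j\delta$. So $\bK^j$ kills $F$ with loss $c$ and gain $j\delta$.

In general, put $\cW=\cW_{\bK^j}(-c,j\delta)$. The natural transformation $e\otimes-$ vanishes on each of the $s$ layers of $F$. Hence its $s$-fold iterate $F\to\cW^{\otimes s}\otimes F$ vanishes. By \eqref{prod}, $\bK^{js}$ kills $F$ with loss $sc$ and gain $j\delta-(s-1)c$ when $j$ is large.
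\end{proof}

\subsection{Objects with a steep resolution}

Let $\Omega_0$ be the identity component of $\Omega$, and let $E_{\Omega_0}$ be the corresponding summand of $E_\Omega$. By Bott \cite{Bo}, $\Omega_0$ has a cell structure of finite type with even cells, and its Pontryagin ring is finitely generated.

\begin{lemma}\label{steep}
For every prime $p$ and every $C>0$, there is a compact object $F$ in the $p$-localization of $\cD$ with the following properties.
\begin{enumerate}
\item $H_*(|F|;\mathbb Q)\ne0$.
\item For every $s\ge1$ there is a triangle $F_{(s)}\to F\to F^{(s)}$ in which $F_{(s)}$ is $Cs$-connective and $F^{(s)}$ is an $s$-fold extension of objects $E_{\Omega_0}$, where the $E$ are $MU$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a $p$-local object $F$ \emph{even} if it is supported on $\Omega_0$, is bounded below, and $H_*(|F|;\Z_{(p)})$ is free, of finite type and concentrated in even degrees. Then $H(F)=H_*(|F|;\F_p)$ is a comodule over $H_*(\Omega_0;\F_p)$ and over the even dual Steenrod algebra $P_*=H_*(BP;\F_p)$. So it is a graded representation of the pro-unipotent group scheme
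\[
\bG=\Spec H_*(\Omega_0;\F_p)\rtimes\Spec P_* .
\]
The functor $H$ is monoidal, and $H(BP_{\Omega_0})$ is the regular representation. Since $\Omega_0$ is simply connected, $F$ and $H(F)$ have the same connectivity.

\smallskip\noindent\textbf{Step 1. Minimal resolutions.}
Let $F$ be even. Choose mod $p$ cohomology classes of $|F|$ dual to a basis of the invariants $H(F)^{\bG}$. By evenness they lift to $BP$-cohomology. By adjunction they give a morphism $F\to E_{\Omega_0}$, where $E$ is a wedge of suspensions of $BP$. On $H$ this morphism is an injective hull, so its cone is again even.

Iterating, we obtain objects $F=F^0,F^1,\dots$ with $H(F^s)^{\bG}=H^s(\bG;H(F))$. The lowest non-zero degree of $H(F^s)$ consists of invariants. Put $F_{(s)}=\Sigma^{-s}F^s$. To prove (2), it is now enough to arrange that
\begin{equation}\label{line}
H^s(\bG;H(F))\text{ lies in internal degrees at least }C's,\qquad C'=C+1 .
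\end{equation}

\noindent\textbf{Step 2. The object.}
Choose $m$ and $r$ with $m\ge C'$ and $p^r\ge C'$. Let $Q_0$ be a skeleton of $\Omega_0$ that carries generators of the Pontryagin ring, and map $\C P^m$ to the constant loop. Put
\[
F_0=\Sigma_\Omega(Q_0\sqcup\C P^m)_{(p)},\qquad W=H(F_0).
\]
The Steinberg module $\St_r$ of $\mathrm{GL}(W)$ is injective over the $r$-th Frobenius kernel \cite[II.10.2]{Ja}. It is the indecomposable tilting module of highest weight $(p^r-1)(\dim W-1,\dots,1,0)$. This partition has distinct parts, so it is $p$-regular. Therefore $\St_r$ is a direct summand of a tensor power $W^{\otimes N}$ \cite{Do,BK}.

By Schur--Weyl duality \cite{dCP}, this summand is the image of an idempotent of $\F_p\Sigma_N$. The idempotent lifts to $\Z_{(p)}\Sigma_N$, because $\mathbb Q\Sigma_N$ is split semisimple \cite[\S\S6, 30]{CR}. The braiding realizes each permutation on the homology of $F_0^{\otimes N}$. So the lift is induced by an endomorphism $\varepsilon$ of $F_0^{\otimes N}$.

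The map from $F_0^{\otimes N}$ to the sum of the telescopes of $\varepsilon$ and $1-\varepsilon$ is an isomorphism on $\Z_{(p)}$-homology, and hence an equivalence. The telescope $F$ of $\varepsilon$ is thus compact and even, with $H(F)=\St_r$. In particular (1) holds.

\smallskip\noindent\textbf{Step 3. The vanishing line.}
We use an immediate property of the cobar complex. If the augmentation ideal of a graded Hopf algebra lies in degrees $\ge C'$, and a comodule lies in degrees $\ge b$, then its $j$-th cohomology lies in degrees $\ge b+jC'$.

Let $\bG_0$ be the kernel of $\bG\to\mathrm{GL}(W)$, and let $\bG_1$ be the preimage of the $r$-th Frobenius kernel. An element acting trivially on $H_*(Q_0)$ lies in $\Spec P_*$. If it also acts trivially on $H_*(\C P^m)$, then the generators of $P_*$ of degree $2(p^j-1)$ with $p^j\le m$ vanish on it. So the augmentation ideal of $\F_p[\bG_0]$ lies in degrees $\ge2m$. The algebra $\F_p[\bG/\bG_1]$ is generated by $p^r$-th powers of matrix coefficients, so its augmentation ideal lies in degrees $\ge2p^r$.

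The quotient $\bG_1/\bG_0$ is a closed subgroup scheme of the Frobenius kernel. Hence $\St_r$ tensored with any representation is injective over it. The Hochschild--Serre spectral sequence gives
\[
H^j(\bG_1;\St_r)=\big(\St_r\otimes H^j(\bG_0;\F_p)\big)^{\bG_1/\bG_0},
\]
which lies in degrees $\ge jC'$. The spectral sequence for $\bG_1\subset\bG$ now gives \eqref{line}.
\end{proof}

\subsection{Descent from complex bordism}

Let $Q\to\Omega$ be a pointed map from a finite complex, and let $c_Q$ be $\rho$ times the maximal speed of its loops. Give weight $0$ to the base point, which is the distinguished cell, and weight $-c_Q$ to all other cells. We call the result a \emph{loop complex}.

\begin{proposition}\label{descent}
Let $\bK$ be a weighted complex such that $[\overline D,\partial D]=0$ in $MU_k(K_{-c},K_\delta)$, where $c\ge0$ and $\delta>0$. Then some product of copies of $\bK$ and of loop complexes kills $\mathbb S$.
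\end{proposition}

\begin{proof}
Define $\bK'$ by lowering the weight of every cell other than $D$ by $\delta/2$. Put $c'=c+\delta/2$. The class of $D$ vanishes in $MU_k(K'_{-c'},K'_{\delta/2})$. By \eqref{proj}, $\bK'$ kills $E_{\Omega_0}$ with loss $c'$ and gain $\delta/2$, for every $MU$-module $E$. Fix a prime $p$, and take $F$ from Lemma~\ref{steep} with $C>2kc'/\delta$.

\smallskip\noindent\textbf{Step 1. A power of $\bK$ kills $F$.}
By Lemma~\ref{kill}, for each $s$ there is an $N$ such that $(\bK')^N$ kills $F^{(s)}$ with loss $sc'$ and gain $1$. Put $\cW'=\cW_{(\bK')^N}(-sc',1)$. Then $e\otimes F$ lifts to a morphism $F\to\cW'\otimes F_{(s)}$.

On the cells of $K^N$ we have two weights, with $\wt'\le\wt$. The natural morphism $\cW'\to\cW_{\bK^N}(-sc',1)$ factors through
\[
\cW''=\Sigma^{-Nk}\,\Sigma_\Omega\big(\{\wt'\ge-sc'\}\cup\{\wt\ge1\},\ \{\wt\ge1\}\big).
\]
Consider a relative cell of this pair with $j$ factors different from $D$. It satisfies $\wt=\wt'+j\delta/2$, so $j<2(1+sc')/\delta$. Its dimension is at least $(N-j)k$. Therefore the connectivity of $\cW''\otimes F_{(s)}$ is at least
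\[
Cs-2k(1+sc')/\delta ,
\]
independently of $N$. This tends to infinity with $s$. Since $F$ is compact, every morphism $F\to\cW''\otimes F_{(s)}$ is null for large $s$. Thus $\bK^N$ kills $F$.

\smallskip\noindent\textbf{Step 2. Removing the twist.}
Let $i\colon\mathbb S\to F'=F\otimes F^\vee$ be the coevaluation. A weighted complex kills $F$ exactly when $e\otimes i=0$.

The target of the adjunction unit $F'\to|F'|_\Omega$ is the filtered colimit of the objects $|F'|\wedge\Sigma_\Omega(Q)$, over finite pointed complexes $Q\to\Omega$. By compactness, the unit factors through one of them. After enlarging $Q$, its composite with $i$ is the product of $|i|$ with the inclusion of the base point. Let $\mathbf Q$ be the corresponding loop complex.

By Step 1 and Lemma~\ref{kill}, some $\bK^N$ kills $F$ with gain greater than $c_Q$. The morphism $|i|$ is the coevaluation of $|F|$. So by \eqref{prod}, $\bK^N\times\mathbf Q$ kills $|F|\wedge\mathbb S$.

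\smallskip\noindent\textbf{Step 3. Conclusion.}
By Lemma~\ref{kill}, the finite $p$-local spectra $E$ such that a power of $\bK^N\times\mathbf Q$ kills $E\wedge\mathbb S$ form a thick subcategory. It contains $|F|$, which has non-zero rational homology. By the thick subcategory theorem \cite[Theorem 7]{HS}, it contains the $p$-local sphere.

So for each $p$ there is a product $\bK_p$ of the required form for which $e$ is annihilated by an integer $m_p$ prime to $p$. Finitely many of the $m_p$ generate the unit ideal of $\Z$. The product of the corresponding $\bK_p$ kills $\mathbb S$.
\end{proof}

\begin{proposition}\label{disc}
If $Y$ satisfies \textup{(b)}, then some admissible generating function satisfies the hypothesis of Proposition~\ref{displace}.
\end{proposition}

\begin{proof}
Say that an admissible $A$ \emph{realizes} $\bK$ if for every $L$ there is a map $K\to\cX(A)$ with the following properties:
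\begin{itemize}
\item it lifts the map to $\Omega$ up to homotopy;
\item $v\ge\min(\wt,L)$ on each cell;
\item it embeds $\overline D$ as a convex neighborhood of $0$ in $V_+$.
\end{itemize}
Since $v$ is superadditive, products of realizable complexes are realizable. Loop complexes are realized with $V=0$.

Take $A$ and the ball from Proposition~\ref{bordism}, and now write $\overline D$ for this ball. Homology has compact supports. So the class of $\overline D$ already vanishes in a finite CW pair $(K,K_1)$ mapping to $(\cX(A),\{v>1\})$, where $K\supset\overline D$ and $K_1\cap\overline D=\partial D$. Choose $c\ge0$ with $v\ge-c$ on $K$. Assign the weights
\[
\infty\text{ on }\partial D,\qquad 1\text{ on }K_1\setminus\partial D,\qquad 0\text{ on }D,\qquad -c\text{ elsewhere}.
\]
Dilate $\overline D$ in $V_+$ until $f\ge L$ on its boundary. Extend this homotopy over $K_1$ within $\{v>1\}$, and then over $K$ within $\{v\ge-c\}$. This shows that $A$ realizes the weighted complex.

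By Proposition~\ref{descent}, some realizable complex kills $\mathbb S$. Let $A$ now denote a function realizing it, and write $\cX=\cX(A)$ and $\cX_+=\{v>0\}$. Taking $L$ large, we find a large ball $\overline D\subset V_+$ such that the morphism $\Sigma_\Omega(\overline D,\partial D)\to\Sigma_\Omega(\cX,\cX_+)$ is null.

Let $\mathcal F$ be the homotopy fiber of $\cX_+\to\cX$. The disc $\overline D$ defines a lift $\partial D\to\mathcal F$. Since $\cX\simeq\Omega$, the stalk of $\Sigma_\Omega(\cX,\cX_+)$ is the suspension spectrum of the unreduced suspension of $\mathcal F$. So the lift is stably null. Hence the map of joins $\partial D*S^{N-1}\to\mathcal F*S^{N-1}$ is null-homotopic for large $N$.

The second join maps to $(\cX_+\times D^N)\cup(\cX\times S^{N-1})$, and this takes the first join to $\partial(\overline D\times D^N)$. So that sphere bounds a disc there. The disc is compact. If the radius of $D^N\subset\R^N$ is large enough, it therefore lies in the set $\{v>0\}$ for the product of $A$ with the admissible function $(\R^N,1,|b|^2)$.
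\end{proof}

\subsection{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Propositions~\ref{disc} and~\ref{displace} give (b)$\Rightarrow$(c). Taking $M=\cO$ gives (c)$\Rightarrow$(a).

Assume (a). Extend a displacing Hamiltonian on $\cO\times T^*T^N$ to a compactly supported function on the Poisson manifold $\g^*\times T^*T^N$. Its flow extends the given one. So it displaces $Z\times T^N$ for some compact neighborhood $Z$ of $Y$. The pullback by $J_L$ displaces $J_L^{-1}(Z)\times T^N$ in $T^*(G\times T^N)$. If $\ms(F)\subset Z$, then $F\boxtimes E_{T^N}$ is torsion by (S2), and so is $F$. This proves (b), both for $E=MU$ and for $E=\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $u$ is not a Toeplitz pattern, apply Proposition~\ref{torsion} and Theorem~\ref{thmB}. If it is one, Proposition~\ref{nontorsion} shows that (b) fails for $E=\Z$. By the preceding proof, the fiber is then not stably displaceable.
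\end{proof}

\begin{proof}[Proof of Corollary~\ref{mono}]
Suppose that a Toeplitz matrix realizes $u_S(t)$. Then $|a_0|=1$, so we may assume $a_0=1$. We use Lemma~\ref{pattern} throughout.

(1) We have $|a_1|\le e^{1-t}$, $|a_2|\le e^2$ and $|a_3|\le e^{3-t}$. So $D_{4,3}=a_1^3-2a_1a_2+a_3$ has absolute value at most $e^{3-t}$. But $(4,3)$ is a break with $h_{4,3}=3$, which is a contradiction.

(2) We have $|a_1|\le1$, $|a_j|=e^j$ for $j=2,3,4$, and $|a_5|,|D_{6,5}|\le e^4$. The polynomial $D_{6,5}$ is $a_5-2a_2a_3$ plus monomials of weighted degree $5$ divisible by $a_1$. Hence $|2|<1$.

For existence, take $K=\F_2(b_2,b_3,b_4,b_6)((T))$ with $|T|=e^{-1}$. Put $a_j=b_jT^{-j}$, where $b_0=1$ and $b_1=b_5=0$. Then $D_{i+j,i}=\Delta_{ij}T^{-ij}$ with $\Delta_{ij}$ a polynomial in the $b$'s. We have $\Delta_{1j}=b_j$. The elements $e_i=\Delta_{i1}$ for $i\le5$ are $0,\ b_2,\ b_3,\ b_2^2+b_4,\ 0$, and $e_6\ne0$ because it involves $b_6$. Next,
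\[
\Delta_{2j}=b_j^2-b_{j-1}b_{j+1},\qquad \Delta_{i2}=e_i^2-e_{i-1}e_{i+1},\qquad\Delta_{33}=b_3^3 ,
\]
and these are non-zero for $2\le i,j\le5$. Finally, $\Delta_{34}$ and $\Delta_{43}$ are linear in $b_6$, with coefficients $\Delta_{23}$ and $\Delta_{32}$. So for $i+j\le7$, the minor $\Delta_{ij}$ vanishes exactly when $(i,j)\in S$. The Newton polygons then give the pattern $u_S(1)$.
\end{proof}

\section{Calculation of the microlocal stalks of Schubert cycles}\label{calc}

It remains to prove Proposition~\ref{local}. We apply \eqref{stalk} to the convex set $P=P'\times P'$. The function $-cw$ equals $f(A_1)+f(A_2)$, where $f$ is affine and invariant under conjugation, with $f(0)=-c/2$ and $f=0$ on $\frac12\Gr$. Let $\psi$ be a test function with $d\psi(g)=(g,y)$, and put $\varphi=-cw-\psi\circ\pi$.

\begin{lemma}\label{first}
Suppose that $\Gamma_{\{\varphi\ge0\}}E_P$ has a non-zero stalk at $a=(A_1,A_2)\in P_\psi$. Then both $A_j$ commute with $y_k$, and both maximize $\tr(y_kA)-f(A)$ on $P'$.
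\end{lemma}

\begin{proof}
Since $P$ is convex, the microsupport of $E_P$ consists of its inward conormals. So $d\varphi_a(b-a)\ge0$ for all $b\in P$. In the second variable, this says that $A_2$ maximizes $\tr(\bar yA)-f(A)$, where
\[
\bar y=\int_0^1\Ad_{\exp sA_2}\,y_k\,ds .
\]
As $P'$ and $f$ are invariant under conjugation, $\bar y$ commutes with $A_2$. The eigenvalues of $A_2$ lie in $[0,\frac12]$. So in an eigenbasis of $A_2$, the averaging multiplies each entry of $y_k$ by a non-zero number. Hence $y_k$ commutes with $A_2$, and $\bar y=y_k$. Conjugation by $\exp A_2$ now leaves $y_k$ unchanged, and the same argument applies to $A_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
By Lemma~\ref{first}, if $(g,y)\in\Lambda(\cK_c)$, then $g\in\mathrm U(k)$ commutes with $y_k$. Conjugation by $g$ fixes $y_j$ for $j\le k$ and preserves the spectrum of $y_j$ for $j\ge k$. This proves (1). In particular, we may test (2) and (3) using $J_R$.

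Suppose that $h(y)<c$. The only maximizer is $0$, so only the apex can contribute to \eqref{stalk}. There $\varphi$ has a strict local minimum, since $d\varphi$ is positive on the cone $P$ away from the apex. So the contribution is $E$, and it restricts isomorphically to the apex. This proves (2).

Now let $y\in U^+_c$. Let $\eta$ be the projection onto the eigenvectors of the $i$ largest eigenvalues of $y_k$. The only maximizer is $\eta/2$. The point $a_*=(\eta/2,\eta/2)$ lies over $(1,0)\in G\times\R$. So both microlocal stalks vanish unless $g=1$ and $\psi(1)=0$, which we now assume. The stalk of $\cK_c$ is then the local cohomology at $a_*$. Put $d=i(k-i)$.

\smallskip\noindent\textbf{Step 1. Reduction to $\Gr\times\Gr$.}
Near $\eta/2$, write $A=e^XBe^{-X}$. Here $B$ is block diagonal with respect to $\eta$, and $X$ is small, anti-Hermitian and block off-diagonal. If $B\in P'$, then
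\[
B=\mathrm{diag}(r/2-B_1,\,B_2),\qquad 0\le r\le1,\qquad B_j\ge0,\qquad\tr B_1=\tr B_2 .
\]
Let $\gamma>0$ be the gap between the $i$-th and $(i+1)$-st eigenvalues of $y_k$. (If $i=k$, then $B_1=0$ and $\gamma$ plays no role.) We have
\[
\tr(y_kB)-f(B)\le\tfrac12h(y)-\tfrac12(1-r)(h(y)-c)-\gamma\tr B_1 .
\]
The terms subtracted on the right are at least a positive multiple of $|B-\eta/2|$. So near $a_*$, moving both $B$'s linearly to $\eta/2$ decreases $\varphi$. The same is true for
\[
\varphi_\epsilon=\varphi-\epsilon|a-a_*|^2,\qquad\epsilon>0\text{ small}.
\]
Thus the local cohomology of both functions can be computed on $\frac12\Gr\times\frac12\Gr$.

\smallskip\noindent\textbf{Step 2. The Hessian.}
On this manifold $w=0$. The involution $\exp(\eta/2)=1-2\eta$ anticommutes with $X$, so $\pi=e^{2X_1}e^{-2X_2}$. The quadratic part of $\varphi$ is therefore a non-zero multiple of
\[
\sqrt{-1}\,\tr\big(y_k[X_1-X_2,X_2]\big),
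\]
plus a quadratic form in $X_1-X_2$. The two blocks of $y_k$ have disjoint spectra, so the pairing $(X,X')\mapsto\tr(y_k[X,X'])$ is non-degenerate. Hence $a_*$ is a non-degenerate critical point of index $2d$. The diagonal copy of $\Gr$ has real dimension $2d$, and $\varphi$ vanishes on it.

\smallskip\noindent\textbf{Step 3. The morphism $D$.}
On $P_\psi$, the function $\varphi_\epsilon$ is negative away from $a_*$. Restriction to the diagonal gives a commutative square
\[
\begin{array}{ccc}
(\Gamma_{\{\varphi_\epsilon\ge0\}}E_P)_{a_*}&\longrightarrow&\Gamma_{\{a_*\}}(\Gr;E)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Gamma(P_\psi;\Gamma_{\{\varphi\ge0\}}E_P)&\longrightarrow&\Gamma(\Gr;E).
\end{array}
\]
The left arrow is an isomorphism, because $\varphi$ and $\varphi_\epsilon$ have the same index and a common maximal negative subspace. The top arrow is an isomorphism, because the tangent space of the diagonal is a maximal negative subspace for $\varphi_\epsilon$. The right arrow, followed by evaluation on the fundamental class, is an isomorphism onto $E[-2d]$.

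So the bottom arrow followed by this evaluation is an isomorphism. That composite is the map induced by $D$ on microlocal stalks, which proves (3).
\end{proof}

\end{document}
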